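\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\bH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ba}{\mathbf a}
\newcommand{\bn}{\mathbf n}
\newcommand{\bt}{\mathbf t}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\sm}{\left(\begin{smallmatrix}}
\newcommand{\esm}{\end{smallmatrix}\right)}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\title[Horocycles and $\theta$-coefficients]{Joint equidistribution on horocycles and the $\theta$-coefficients of Mazur and Rubin}
\author{Claude}
\date{Autonomous unpublished manuscript}

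\begin{document}

\begin{abstract}
We prove that the $\theta$-coefficients of a weight $2$ newform over real abelian fields of large degree are asymptotically Gaussian, with the variance expected by Mazur and Rubin, under a mild Diophantine condition. The index of the field in the cyclotomic field of conductor $q$ may be as large as $\exp((\log q)^{1-\epsilon})$. The main tool is an effective joint equidistribution theorem for rational points on any number of horocycles, at unrelated heights.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The conjectures of B.~Mazur and K.~Rubin \cite{MR} on ranks of elliptic curves over abelian fields come from a probabilistic model for certain sums of modular symbols, the $\theta$-coefficients. Much has since been proved about a single modular symbol. Here we determine the distribution of the sums, for fields of large degree.

Let $f(z)=\sum_{n\ge1}a_f(n)e(nz)$, where $e(z)=e^{2\pi iz}$, be a newform of weight $2$ for $\Gamma_0(N)$. With the normalization of \cite{DHKL}, set, for $r\in\Q$,
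\[
\langle r\rangle^+=2\pi\int_{i\infty}^r\Re(if(z)\,dz),
\qquad
C_f=\frac{16\pi^2}{\vol(\Gamma_0(N)\backslash\bH)}\int_{\Gamma_0(N)\backslash\bH}|f(z)|^2\,dx\,dy .
\]
Let $F$ be a real abelian field of conductor $q$. Let $H\subset(\Z/q\Z)^\times$ be the subgroup fixing $F$, and write $|H|=2k$. Up to a constant factor, the $\theta$-coefficients of $F$ are the numbers
\[
\theta_F(a)=\sum_{h\in H/\{\pm1\}}\Big\langle\frac{ha}{q}\Big\rangle^+,\qquad a\in(\Z/q\Z)^\times .
\]
Their Fourier transform at a character $\chi$ of $F$ of conductor $q$ is a constant multiple of $\tau(\bar\chi)L(f,\chi,1)$.

If the $k$ summands were independent, $\theta_F(a)$ would be approximately normal with variance $C_fk\log q$. Mazur and Rubin found numerically that this is not what happens in small degree, but that the distribution approaches this normal law as the degree grows. The source of the difficulty can be seen in the formula
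\[
\theta_F(a)=2\pi\sum_{h\in H/\{\pm 1\}}\int_0^\infty\Re f\Big(\frac{ha}{q}+iy\Big)dy .
\]
We integrate over $k$ geodesics, each of which spends time about $2\log q$ before returning to a cusp. All of them are determined by one residue $a$, and hence by the first half of any one of them.

For $k=1$, the Gaussian law was proved on average over $q$ by Petridis and Risager \cite{PR}, and very recently for individual $q$ by Kim and Lee \cite{KL}. The mean over an interval of numerators was found in \cite{DHKL}, and the variance for prime $q$ in \cite{BFKMMS}. For $k>1$, the results we know of concern second moments: see \cite{BBMM} for powers of a fixed prime, and \cite{GZ} for an upper bound with applications to Iwasawa theory.

If $b$ is congruent to a fixed rational number, then $\langle a/q\rangle^+$ and $\langle ba/q\rangle^+$ are in general correlated \cite[Chapter 9]{BFKMMS}. So some hypothesis on $H$ is needed. We express it through the \emph{height} of $b\in(\Z/q\Z)^\times$,
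\[
\hgt(b)=\min\{|uv| : u,v\in\Z\setminus\{0\},\ v\equiv bu \bmod q\}\le q .
\]
In all that follows, $a$ is uniformly distributed in $(\Z/q\Z)^\times$. Our main result is the following.

\begin{thm}\label{MAIN}
Fix $\epsilon>0$. Let $F$ run through real abelian fields whose conductors $q$ are prime to $N$ and tend to infinity. Suppose that
\begin{equation}\label{hyp}
\hgt(h)\ge(2k)^{(\log q)^\epsilon}\qquad\text{for all }h\in H\setminus\{\pm1\}.
\end{equation}
Then $\theta_F(a)/\sqrt{C_fk\log q}$ converges in distribution to the standard normal law, and its second moment tends to $1$.
\end{thm}

For prime conductors, \eqref{hyp} can be replaced by a condition on the degree.

\begin{cor}\label{primes}
Fix $0<\epsilon<1$. The conclusion of Theorem~\ref{MAIN} holds for the real abelian fields $F$ of prime conductor $q\to\infty$ such that
\begin{enumerate}
\item $[F:\Q]\ge q(\log q)^{-1+\epsilon}$, with no exceptions;
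\item $[F:\Q]\ge q\exp(-(\log q)^{1-\epsilon})$, provided $q$ avoids a set of primes which has $x^{o(1)}$ elements up to $x$.
\end{enumerate}
\end{cor}

The group structure of $H$ plays no role in the proof. We deduce Theorem~\ref{MAIN} from a statement about arbitrary multipliers.

\begin{thm}\label{indep}
Fix $\epsilon>0$ and let $q\to\infty$ through integers prime to $N$. Let $b_1,\dots,b_k\in(\Z/q\Z)^\times$ and $c_1,\dots,c_k\in[-1,1]$, where $k$ may vary with $q$. Suppose that $\sum c_i^2\ge\epsilon k$ and that $\hgt(b_i/b_j)\ge(2k)^{(\log q)^\epsilon}$ for $i\ne j$. Then
\[
\Big(C_f\log q\sum_ic_i^2\Big)^{-1/2}\sum_{i=1}^kc_i\Big\langle\frac{b_ia}{q}\Big\rangle^+
\]
converges in distribution to the standard normal law, and its second moment tends to $1$.
\end{thm}

By the Cram\'er--Wold theorem, any fixed number of these symbols are asymptotically independent. The same is true of any fixed number of coefficients $\theta_F(b_ia)$, if \eqref{hyp} holds for $H$ and also for the elements of the cosets $(b_i/b_j)H$, $i\neq j$.

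The proof depends on an equidistribution theorem, Theorem~\ref{joint}, whose simplest case is this. Fix $n$, $\delta>0$ and bounded Lipschitz functions $\phi_1,\dots,\phi_n$ on $\mathrm{SL}_2(\Z)\backslash\bH$, with its invariant probability measure. Let $q^{\delta-1}\le y_j\le q^{1-\delta}$ and $\exp((\log q)^\delta)\le R\le q^\delta$. If $\max(y_i/y_j,y_j/y_i,\hgt(b_i/b_j))\ge R$ for all $i\ne j$, then
\begin{equation}\label{classical}
\frac1{\varphi(q)}\sum_{a\in(\Z/q\Z)^\times}\prod_{j=1}^n\phi_j\Big(\frac{b_ja+iy_j}{q}\Big)
=\prod_{j=1}^n\int\phi_j+O\big(R^{-1/(\log\log q)^{5n}}\big).
\end{equation}
For $n=2$ and $y_1=y_2=1$ this is the setting of the unipotent mixing conjecture of Blomer and Michel \cite{BM}; see \cite{As} for composite moduli. For a typical multiplier their method uses a sieve and saves a small power of $\log q$. The joinings theorem of Einsiedler and Lindenstrauss \cite{EL} can handle several factors, but gives no rate. We need arbitrarily many factors, heights on both sides of $1/q$, and a saving larger than any power of $k\log q$.

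Our results do not reach fields of bounded degree, and they do not imply the conjectures of \cite{MR} on ranks.

\subsection{Outline of the proof of Theorem~\ref{MAIN}}
In Section~\ref{expr} we write a modular symbol as an integral over points $x(a,y)$ of an adelic quotient. Multiplying $a$ by a small prime then amounts to moving to a Hecke neighbour. Section~\ref{props} collects properties of these points. In particular, we attach to a point its \emph{pattern} modulo $r$, which takes about $r^2$ values.

In Section~\ref{corr} we prove \eqref{classical} by induction on $n$. Suppose that $n$ points are correlated. We average the correlation over the divisors of a product of small primes. This gives a test that is passed by our points and by their multiples, but by only about the square root of the number of all their Hecke neighbours. It follows that, for a suitable $r$ and a large set of $a$, the $n$ patterns together take about $r^n$ values (Proposition~\ref{few}). If $n\ge3$ this is impossible, because $n-1$ of the patterns are already spread over $r^{2n-2}$ values. If $n=2$, it says that the first pattern almost determines the second. By using two disjoint sets of primes, we show that this remains true when both points are moved to greater heights. There it can be refuted by Poisson summation (Lemma~\ref{poisson}).

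In Section~\ref{PfMAIN} we deduce the central limit theorems by estimating cumulants.

Several ideas are borrowed. Averaging a torus period over small primes comes from Venkatesh \cite{Ve}; another use of many small primes in joint equidistribution is in \cite{BBR}. The counting of patterns is a finite counterpart of the entropy arguments of \cite{EL}, and the way a fixed cost is spread over many primes is in the spirit of Tao's entropy decrement argument \cite{Ta}. The treatment of cumulants follows Bj\"orklund and Gorodnik \cite{BG}.

\section{An expression for the modular symbols}\label{expr}

Throughout, $q$ is large and prime to $N$. The symbols $\E$ and $\PP$ refer to the random residue $a$ unless indicated otherwise, $\bar a$ is the inverse of $a$ modulo $q$, and $\sigma_0$ is the divisor function.

Let $G=\mathrm{PGL}_2$. Let $\A=\R\times\A_\fin$ be the ring of adeles with the primes dividing $q$ left out, and let $\Z_{(q)}$ be the ring of fractions with denominator prime to $q$. Put
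\[
\Gamma=G(\Z_{(q)}),\qquad X=\Gamma\backslash G(\A),\qquad K=\prod_{p\nmid q}K_p,\qquad K_p=G(\Z_p).
\]
Thus $X$ is the usual adelic quotient of $G$ divided by $\prod_{p\mid q}G(\Z_p)$. We give it the invariant probability measure. A rational matrix $g$ is embedded diagonally in $G(\A)$, with components $g_\infty$ and $g_\fin$. For $M$ prime to $q$, let $K[M]$ be the group of elements of $K$ that are diagonal modulo $M$. Set
\[
\ba(t)=\sm t&0\\0&1\esm,\quad \bn(h)=\sm1&h\\0&1\esm,\quad w=\sm0&-1\\1&0\esm,\quad g_a=\sm1&a\\0&q\esm,
\]
and define
\[
x(a,y)=\Gamma g_a\,\ba(y)_\infty\in X\qquad(a\in\Z/q\Z,\ y>0).
\]
We have $g_a\ba(t)=\ba(t)g_{a/t}$ and $g_a\bn(h)=g_{a+h}$, and $g_aw\in G(\Z)g_{-\bar a}$ when $a$ is a unit. Hence, for positive $t\in\Z_{(q)}^\times$ and $h\in\Z$,
\begin{align}
x(a,y)\,\ba(t)&=x(\bar ta,y),\label{mult}\\
x(a,y)\,\bn(h/y)_\infty\bn(h)_\fin&=x(a+h,y),\label{add}\\
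x(a,y)\,w&=x(-\bar a,1/y).\label{flip}
\end{align}

Let $\omega$ be the function on $X$ that is invariant under the elements of $K$ which are upper triangular modulo $N$, and satisfies $\omega(\Gamma g)=2\pi\Re (f|_2g)(i)$ for $g$ in the identity component $G(\R)^0$. Then $\omega(x(a,y))=2\pi(y/q)\Re f((a+iy)/q)$, and so
\begin{equation}\label{integral}
\Big\langle\frac aq\Big\rangle^+=\int_{-\infty}^\infty\omega(x(a,e^s))\,ds .
\end{equation}
The function $\omega$ is bounded and Lipschitz, and has mean zero. The formula for the matrix coefficient of a lowest weight vector of weight $2$ gives
\begin{equation}\label{rho}
\int_X\omega(z)\,\omega(z\ba(e^s)_\infty)\,dz=\frac{C_f}{8\cosh^2(s/2)} .
\end{equation}

We first show that the two ends of \eqref{integral} can be discarded.

\begin{lem}\label{ends}
Assume the hypotheses of Theorem~\ref{indep}. For $0<\delta\le1/40$ put $T=(1-\delta)\log q$ and
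\[
S(a)=\sum_ic_i\Big\langle\frac{b_ia}q\Big\rangle^+,\qquad
S_\delta(a)=\sum_ic_i\int_{-T}^T\omega(x(b_ia,e^s))\,ds .
\]
Then $\E|S-S_\delta|^2\ll_f\delta k\log q$ when $q$ is large in terms of $\delta$ and $\epsilon$.
\end{lem}

\begin{proof}
Since heights are at most $q$, we have $k=q^{o(1)}$. The part $s>T$ of \eqref{integral} is the real part of
\[
\sum_{u\ge1}\frac{a_f(u)}u e^{-2\pi u/Z}e\Big(\frac{ua}q\Big),\qquad Z=q^\delta .
\]
By the Atkin--Lehner relation (see \cite[\S3.2]{DHKL}), the part $s<-T$ is, up to sign, the same expression with $Z=Nq^\delta$ and with $-\overline{Na}$ in place of $a$. As $\hgt(\bar b)=\hgt(b)$, both parts are treated in the same way. By the evaluation of Ramanujan sums, it suffices to bound
\[
\sum_{i,j}\sum_{u,v\ge1}\frac{|a_f(u)a_f(v)|}{uv}\,\frac{e^{-2\pi(u+v)/Z}}{\varphi(d)},
\]
where $d$ is the denominator of $(b_iu-b_jv)/q$ in lowest terms. Recall that $|a_f(u)|\le\sigma_0(u)\sqrt u$. The terms with $\max(u,v)>q^{1/20}$ or $d>q^{1/4}$ contribute $o(1)$.

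For the other terms, $(du,dv)$ lies in the lattice $\{b_iu\equiv b_jv \bmod q\}$, of index $q$, and has coordinates at most $q^{3/10}$. Any two such lattice vectors are proportional. If $i=j$ this forces $u=v$, and the Rankin--Selberg bound gives $O_f(\delta\log q)$ for each $i$.

If $i\ne j$, then $(u,v)=t(u_0,v_0)$ for a fixed primitive vector $(u_0,v_0)$. Let $d_0$ be the value of $d$ for $t=1$. Then $d=d_0/(d_0,t)$ and $d_0^2u_0v_0\ge\hgt(b_i/b_j)$. The contribution of $(i,j)$ is therefore
\[
\ll(u_0v_0)^{-1/3}\sum_{t\le q}\frac{\sigma_0(t)^2}{t}\Big(\frac{(d_0,t)}{d_0}\Big)^{2/3}
\ll\frac{(\log q)^4}{(u_0v_0)^{1/3}d_0^{1/2}}\le\frac{(\log q)^4}{\hgt(b_i/b_j)^{1/4}} .
\]
The sum of these over $i\neq j$ is $o(1)$.
\end{proof}

The moments of $S_\delta$ are integrals of correlations of the points $x(b_ia,y)$. To state what we prove about them, fix a left invariant Riemannian metric on $G(\R)^0$ that is also right invariant under rotations. A \emph{test function of complexity $Q$} is a function $\phi:X\to[-1,1]$ that is $K[M]$-invariant for some $M\le Q$ prime to $q$, and satisfies
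\[
|\phi(zg)-\phi(z)|\le Q\dist(1,g)\qquad(z\in X,\ g\in G(\R)^0).
\]
We call points $x_j(a)=x(b_ja,y_j)$, $1\le j\le n$, \emph{$Q$-equidistributed} if
\[
\Big|\E\prod_j\phi_j(x_j(a))-\prod_j\int_X\phi_j\Big|\le\frac1Q
\]
for all test functions $\phi_j$ of complexity $Q$. We call them \emph{$R$-separated} if
\[
\max\big(y_i/y_j,\ y_j/y_i,\ \hgt(b_i/b_j)\big)\ge R\qquad(i\ne j).
\]

\begin{thm}\label{joint}
Fix $n\ge1$ and $0<\delta<1$, and let $q$ be sufficiently large. Suppose that $q^{\delta-1}\le y_j\le q^{1-\delta}$ and $\exp((\log q)^\delta)\le R\le q^\delta$. If $x_1,\dots,x_n$ are $R$-separated, then they are $R^{1/(\log\log q)^{5n}}$-equidistributed.
\end{thm}

The form $f$ does not occur in this theorem, and its proof is valid for all large $q$. The proof occupies the next two sections, where implied constants may depend on $n$ and $\delta$.

\section{Properties of the points \texorpdfstring{$x(a,y)$}{x(a,y)}}\label{props}

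\subsection{Spectral bounds}
We use two standard facts. The first is the decay of matrix coefficients that follows from Selberg's eigenvalue bound (see \cite[\S9]{Ve}). There are absolute constants $c,C>0$ such that, for test functions $\phi,\psi$ of complexity $Q$ and $g\in G(\R)^0$,
\begin{equation}\label{mixing}
\int_X\phi(zg)\psi(z)\,dz=\int_X\phi\int_X\psi+O(Q^C\|g\|^{-c}).
\end{equation}
Here $\|g\|$ is the largest absolute value of an entry of $g$, scaled so that $|\det g|=1$.

The second is the bound of Kim and Sarnak \cite{KS}. On $K_p$-invariant functions in $L^2(X)$ that are orthogonal to the one-dimensional representations, the Hecke operator $T_p$ (the sum over the $p+1$ neighbours in the tree of $G(\Q_p)$) has norm at most $2p^{1/2+7/64}$. Let $\phi,\psi$ be two such functions, and suppose that $h\in G(\Q_p)$ moves the base vertex a distance $j\in\{1,2\}$. Since the sum over the sphere of radius $2$ is $T_p^2-(p+1)$, we get
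\begin{equation}\label{hecke}
\Big|\int_X\phi(zh)\psi(z)\,dz\Big|\le(2p^{-25/64})^j\|\phi\|_2\|\psi\|_2 .
\end{equation}
When several primes are involved, the factors multiply. The orthogonality condition holds for any function of mean zero that is invariant under a compact open subgroup whose determinants exhaust the units. This applies to $K[M]$. It still applies if some factors $K_p$ are replaced by the stabilizer of two vertices of the tree.

\subsection{Equidistribution of one point}
The next lemma is proved by the method of \cite[\S3]{Ve}.

\begin{lem}\label{one}
There is $c_0=c_0(\delta)\in(0,1/2]$ such that, for large $q$ and $q^{\delta/2-1}\le y\le q^{1-\delta/2}$, the point $x(ba,y)$ is $q^{c_0}$-equidistributed.
\end{lem}

\begin{proof}
We may take $b=1$ and, by \eqref{flip}, $y\ge1$. Let $\phi$ be a $K[M]$-invariant test function of complexity $Q$ and mean zero. Put $v=y/q\le q^{-\delta/2}$. The absolute constants $c,C$ may change from line to line.

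For $\kappa\in K$, the function $\Phi(u)=\phi(\Gamma\,\bn(u)_\infty\ba(v)_\infty\kappa)$ has period $M$. Thicken the closed horocycle at height $1$ by a bump function of radius $\rho$ on the lower triangular group, which $\ba(v)$ does not expand. By \eqref{mixing}, the mean of $\Phi$ is $\ll Q\rho+(Q/\rho)^Cv^c$, and hence $\ll Q^Cv^c$. Now apply this to the products $\phi(z\bn(h)_\infty)\phi(z\bn(h')_\infty)$, whose integrals over $X$ are bounded by \eqref{mixing}. By Cauchy--Schwarz, each Fourier coefficient of $\Phi$ satisfies
\begin{align*}
|\widehat\Phi(j)|^2&\le\frac1{B^2}\int_0^B\!\!\int_0^B\Big|\frac1M\int_0^M\Phi(u+hv)\Phi(u+h'v)\,du\Big|dh\,dh'\\
&\ll Q^C(B^{-c}+B^Cv^c)
\end{align*}
for every $B\ge1$. Thus $\widehat\Phi(j)\ll Q^Cq^{-c\delta}$ for all $j$.

Remove the condition $(a,q)=1$ by M\"obius inversion. For small $\alpha>0$, the divisors $d>q^\alpha$ of $q$ contribute $q^{-\alpha+o(1)}$. For $d\le q^\alpha$, split the multiples $a$ of $d$ modulo $qM$ into classes modulo $dM$. On each class $\phi(x(a,y))=\Phi(a/q)$ for a fixed $\kappa$, and we must average $\Phi$ over $q/d$ equally spaced points of $\R/M\Z$. Since $\Phi$ is $O(Qq)$-Lipschitz, it differs from its Fej\'er mean of degree $q^{1+\alpha}$ by $O(Q^2q^{-\alpha}\log q)$. Only $O(q^{2\alpha})$ frequencies of this mean survive the averaging. Therefore
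\[
\E\,\phi(x(a,y))\ll Q^Cq^{o(1)}(q^{-\alpha}+q^{2\alpha-c\delta}),
\]
and we take $\alpha=c\delta/3$.
\end{proof}

\subsection{Patterns}
Fix a fundamental domain for $G(\Z)\backslash G(\R)$ lying over the usual one in $\bH$. Each $z\in X$ can be written uniquely as $\Gamma g(z)\kappa(z)$, with $g(z)$ in this domain and $\kappa(z)\in K$. The \emph{pattern} of $z$ modulo $M$ is
\[
\pi_M(z)=\kappa(z)K[M]\in\Pi_M=K/K[M].
\]
It records the two lines spanned modulo $M$ by the columns of $\kappa(z)$. We have $|\Pi_M|=M^2\prod_{p\mid M}(1+1/p)$, and $\Pi_{MM'}=\Pi_M\times\Pi_{M'}$ if $(M,M')=1$. Given a large parameter $Y$, we call $z$ \emph{bounded} if $\|g(z)\|\le Y$.

\begin{lem}\label{nonconc}
Suppose that $x_1,\dots,x_n$ are $Q$-equidistributed, with $Y^2\le Q$ and $|\Pi_M|^n\le Q$. Then each $x_j(a)$ is bounded with probability $1-O(Y^{-2})$. For any $\xi_1,\dots,\xi_n\in\Pi_M$,
\[
\PP\big(x_j(a)\text{ is bounded and }\pi_M(x_j(a))=\xi_j\text{ for all }j\big)\ll\big(Y^2/|\Pi_M|\big)^n .
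\]
\end{lem}

\begin{proof}
The indicator function of a $K[M]$-invariant set $\Omega$ is majorized by the test function $\max(0,1-\inf\{\dist(1,g):zg\in\Omega\})$, of complexity $M$. The integral of this function is $O(Y^{-2})$ when $\Omega$ is the set of unbounded points. It is $O(Y^2/|\Pi_M|)$ when $\Omega$ is the set of bounded points with a given pattern.
\end{proof}

\begin{lem}\label{transfer}
Let $h\in G(\A_\fin)$ satisfy $h^{-1}K[M]h\subset K[M']$. Let $z$ run through the bounded points with a given pattern modulo $M$, and $g$ through the elements of $G(\R)$ with $\|g\|\le Y$. Then those points $zgh$ which are bounded have $O(Y^{24})$ different patterns modulo $M'$.
\end{lem}

\begin{proof}
Write $\kappa(z)=\kappa_0\kappa$ with $\kappa_0$ fixed and $\kappa\in K[M]$. For some $\gamma\in\Gamma$ we have $g(zgh)=\gamma g(z)g$ and $\kappa(zgh)=\gamma\kappa_0h\cdot h^{-1}\kappa h$. So $\|\gamma\|\le4Y^3$ and $\gamma\kappa_0h\in K$, and $\gamma$ determines $\pi_{M'}(zgh)$. If $\gamma,\gamma'$ are two such elements, then $\gamma'\gamma^{-1}$ lies in $G(\Z)$ and has norm $O(Y^6)$.
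\end{proof}

\subsection{Two points whose heights have a large product}
By \eqref{add}, the pattern of $x(a,y)$ modulo $r$ hardly changes when $a$ moves by multiples of $r$ in an interval of length $y$. We now show that, if $yy'$ is large, the short vectors of the lattice attached to $x(ba,y')$ do change modulo $r$.

\begin{lem}\label{poisson}
Fix $A\ge1$. Suppose that $(r,q)=1$, that $rY\log q=L^{o(1)}$, and that
\[
L/q\le y'\le y\le q/L,\quad yy'\ge L^2,\quad y'\ge L^{-A},\quad \max(y/y',\hgt(b))\ge L^2 .
\]
Put $U=Y\sqrt{q/y'}$, $V=Y\sqrt{qy'}$ and $J=\lfloor y/r\rfloor$. Let $\mathcal S\subset\Z/q\Z$, and for each $a\in\mathcal S$ let $(u_a,v_a)\in\Z^2$ be a non-zero vector with
\[
v_a\equiv abu_a \bmod q,\qquad |u_a|\le U,\qquad|v_a|\le V .
\]
Assume that, on each progression $\{a_0+rj:1\le j\le J\}$, these vectors occupy at most $D\ge1$ classes modulo $r$. Then $|\mathcal S|/q\ll_A Y^2D/r^2$.
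\end{lem}

\begin{proof}
Note that $U\ge r$ and $J\ge1$. Also $V<q$, so $u_a\ne0$. Fix a Schwartz function $W\ge0$ with $W\ge1$ on $[-1,1]$ and $\widehat W$ supported in $[-1,1]$. For $\xi\in(\Z/r\Z)^2$ and $a\in\Z/q\Z$ put
\[
N_\xi(a)=\sum_{\substack{(u,v)\equiv\xi \bmod r\\ 0<|u|\le U,\ v\equiv abu \bmod q}}W\Big(\frac vV\Big),
\qquad
\widetilde N_\xi(a)=\frac1J\sum_{j\in\Z}W\Big(\frac jJ\Big)N_\xi(a+rj).
\]
By positivity, there are sets $\Xi(a)$ of at most $D$ classes such that
\begin{equation}\label{positivity}
|\mathcal S|\le\sum_{a \bmod q}\ \sum_{\xi\in\Xi(a)}\widetilde N_\xi(a).
\end{equation}
Apply Poisson summation in $v$ modulo $qr$, and let $\nu$ be the product of $u$ and the dual variable. This gives
\[
N_\xi(a)=\beta(0)+\sum_{0<|\nu|\le Z}\beta(\nu)\,e\Big(\frac{\bar rb\nu a}q\Big),\qquad Z=\frac{qr}{y'},
\]
where $\beta(0)\ll UV/(qr^2)=Y^2/r^2$ and $\beta(\nu)\ll\sigma_0(|\nu|)V/(qr)\le\sigma_0(|\nu|)YZ^{-1/2}$. The passage to $\widetilde N_\xi$ multiplies $\beta(\nu)$ by a bounded factor. This factor vanishes unless $b\nu\equiv\mu \bmod q$ for some $|\mu|\le q/J$. Let $\mathcal N$ be the set of such $\nu$ with $0<|\nu|\le Z$.

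The vectors $(\mu\sqrt{y/y'},\nu\sqrt{y'/y})$ with $\mu\equiv b\nu \bmod q$ form a lattice of covolume $q$. Its non-zero vectors have length at least $L$. Indeed, the length is at least $\max(y/y',|\mu\nu|)^{1/2}$ if $\mu\nu\ne0$, and at least $q\sqrt{y'/y}$ otherwise. The elements of $\mathcal N$ give non-zero lattice vectors of length $O(\ell)$, where $\ell=qr/\sqrt{yy'}\le qr/L$. Hence
\[
|\mathcal N|\ll\frac{\ell^2}q+\frac\ell L\ll\frac{\ell r}L,
\qquad\text{and}\qquad \Delta:=\frac{|\mathcal N|}Z\ll\frac rL\sqrt{\frac{y'}y}.
\]
Each class modulo $q$ contains $O(\lambda)$ integers $|\nu|\le Z$, where $\lambda=1+r/y'\le L^{A+o(1)}$. Since $y'\le y$ and $yy'\ge L^2$, we have $\lambda\Delta\ll r/L$. Parseval's identity and H\"older's inequality with exponent $p=4(A+1)$ now give
\begin{align*}
\frac1q\sum_{a \bmod q}|\widetilde N_\xi(a)-\widetilde\beta(0)|^2
&\ll\frac{\lambda Y^2}Z\sum_{\nu\in\mathcal N}\sigma_0(|\nu|)^2\\
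&\ll Y^2\lambda^{1/p}(\lambda\Delta)^{1-1/p}(\log q)^{O_A(1)}\ll L^{-1/2},
\end{align*}
where $\widetilde\beta(0)\ll Y^2/r^2$ is the term with $\nu=0$. So \eqref{positivity} yields $|\mathcal S|/q\ll Y^2D/r^2+r^2L^{-1/4}$, and the first term dominates.
\end{proof}

\section{The asymptotics of the correlations as \texorpdfstring{$q\to\infty$}{q tends to infinity}}\label{corr}

In this section we prove Theorem~\ref{joint}. Let $n\ge2$. Suppose that every proper subfamily of $x_1,\dots,x_n$ is $Q$-equidistributed, where $\exp((\log q)^{\delta/2})\le Q\le q$. Put
\[
\Lambda=\log\log q,\qquad \eta=Q^{-1/\Lambda^5},\qquad P=Q^{1/\Lambda^2},\qquad Y=P^{\Lambda^{3/2}} .
\]
The word ``bounded'' refers from now on to this $Y$. The parameters satisfy
\begin{equation}\label{sizes}
(\eta^{-1}\log q)^{\Lambda^2}=P^{o(1)},\qquad P=Y^{o(1)},\qquad Y=Q^{o(1)} .
\end{equation}
We want to show that the whole family is $\eta^{-1/2}$-equidistributed. If it is not, write each test function as its mean plus twice a test function of mean zero, and expand the product. Since $2^n\eta+3^n/Q\le\eta^{1/2}$, we find test functions $\phi_j$ of mean zero and complexity $1/\eta$ such that
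\begin{equation}\label{assume}
\Big|\E\prod_{j=1}^n\phi_j(x_j(a))\Big|\ge\eta .
\end{equation}
We assume \eqref{assume} and derive a contradiction.

\subsection{Correlated points have few patterns}
Let $\phi_j$ be $K[M_j]$-invariant, with $M_j\le1/\eta$. Let $M_0$ be the product of the first $s=\lceil8n\log P\rceil$ primes $p\ge37$ that do not divide $qM_1\cdots M_n$. These primes are at most $(\log q)^2$, so
\[
M:=M_0M_1\cdots M_n=P^{O(\Lambda)}=Y^{o(1)} .
\]
A \emph{step} is a ratio $t=l/l'$ of two primes in $[P,2P]$ that do not divide $qM$. A random step is obtained by choosing $l$ and $l'$ independently and uniformly. For a tuple $\bt=(t_1,\dots,t_m)$ of steps, let $r(\bt)$ be the product of the $2m$ primes involved. We call $\bt$ \emph{simple} if these primes are distinct. For $m\le\Lambda^2$, a random tuple is simple with probability $1-O(P^{-1+o(1)})$.

\begin{prop}\label{few}
Assume \eqref{assume}, and let $1\le m\le\Lambda^2$. One can attach to each $m$-tuple $\bt$ of steps a set $\mathcal S(\bt)\subset(\Z/q\Z)^\times$, on which all the $x_j(a)$ are bounded, so that the following hold.
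\begin{enumerate}
\item The average of $\PP(\mathcal S(\bt))$ over $\bt$ is at least $\eta^{3m}=P^{-o(1)}$.
\item If $\bt$ is simple, then $\big(\pi_{r(\bt)}(x_j(a))\big)_{j\le n}$ takes at most $Y^{6n}P^{2nm}$ values on $\mathcal S(\bt)$.
\end{enumerate}
\end{prop}

For comparison, $|\Pi_{r(\bt)}|^n\ge P^{4nm}$. To prove the proposition, define a function on $X^n$ by
\[
\Psi(z_1,\dots,z_n)=2^{-s}\sum_{d\mid M_0}\prod_{j=1}^n\phi_j(z_j\ba(d)).
\]
In each variable it is $K[M]$-invariant and $Y^{o(1)}$-Lipschitz. Write $\mathbf x(a)=(x_1(a),\dots,x_n(a))$. By \eqref{mult} and \eqref{assume}, $|\E\,\Psi(\mathbf x(a))|\ge\eta$. Hence
\begin{equation}\label{C}
\PP(\mathcal C)\ge\eta/2,\qquad\text{where}\quad\mathcal C=\{a:|\Psi(\mathbf x(a))|\ge\eta/2\}.
\end{equation}

Let $t=l/l'$ with $l\ne l'$, and put $K_t=K_l\times K_{l'}$. In $G(\Q_l)\times G(\Q_{l'})$, the double coset $K_t\ba(t)K_t$ is a union of $(l+1)(l'+1)$ cosets $hK_t$. Choose representatives and give each of them the real component $\ba(t)_\infty$. Call the resulting set $\mathcal H_t$, and put
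\[
\mathcal E_t(z_1,\dots,z_n)=\sum_{h_1,\dots,h_n\in\mathcal H_t}\Psi(z_1h_1,\dots,z_nh_n)^2 .
\]
This sum has $\asymp P^{2n}$ terms.

\begin{lem}\label{energy}
We have $\E\,\mathcal E_t(\mathbf x(a))\ll P^n$.
\end{lem}

\begin{proof}
Expanding the square shows that $\mathcal E_t$ is the average over $d,d'\mid M_0$ of $\prod_j\Theta_j(z_j)$, where
\[
\Theta_j(z)=\sum_{h\in\mathcal H_t}\phi_j(zh\ba(d))\,\phi_j(zh\ba(d')).
\]
The functions $(\Theta_j/|\mathcal H_t|)^2$ are test functions of complexity $Y$. Apply Cauchy--Schwarz, and then the equidistribution of $x_1$ and of $x_2,\dots,x_n$. This gives
\begin{equation}\label{CS}
\Big|\E\prod_j\Theta_j(x_j(a))\Big|^2\le\big(\|\Theta_1\|_2^2+1\big)\Big(\prod_{j\ge2}\|\Theta_j\|_2^2+1\Big).
\end{equation}

Fix $j$. As $\phi_j$ is $K_t$-invariant, we may delete the components of $\ba(d)$ and $\ba(d')$ at $l$ and $l'$. They then commute with $\mathcal H_t$. With $\Phi_{h,h'}(z)=\phi_j(zh)\phi_j(zh')$, we obtain
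\[
\|\Theta_j\|_2^2=\sum_{h,h'\in\mathcal H_t}\int_X\Phi_{h,h'}(z\ba(d))\,\Phi_{h,h'}(z\ba(d'))\,dz .
\]
Let $\nu$ be the number of primes that divide exactly one of $d,d'$. At these primes $\Phi_{h,h'}$ is $K_p$-invariant and $2p^{-25/64}\le1/2$. So \eqref{hecke}, applied to $\Phi_{h,h'}$ minus its mean, bounds the integral by $(\int_X\Phi_{h,h'})^2+2^{-\nu}$.

Next, $\int_X\Phi_{h,h'}$ is a matrix coefficient of $\phi_j$. If $h$ and $h'$ give different vertices at $l$, these vertices are at distance $2$, and \eqref{hecke} supplies a factor $4l^{-25/32}$. The same holds at $l'$. Thus, for each $h$,
\[
\sum_{h'}\Big(\int_X\Phi_{h,h'}\Big)^2\le(1+16\,l^{-9/16})(1+16\,l'^{-9/16})\ll1 .
\]
It follows that $\|\Theta_j\|_2^2\ll P^2+2^{-\nu}P^4$. The average of $2^{-\nu}$ over $d,d'$ is $(3/4)^s\le P^{-2n}$. Since $n\ge2$, \eqref{CS} gives $\E\,\mathcal E_t(\mathbf x(a))\ll P^n+P^{2n}(3/4)^s\ll P^n$.
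\end{proof}

\begin{proof}[Proof of Proposition~\ref{few}]
Call a step $t=l/l'$ \emph{good for $a$} if $l\ne l'$, all the $x_j(a)$ are bounded, and for both signs
\[
t^{\pm1}a\in\mathcal C,\qquad \mathcal E_{t^{\pm1}}(\mathbf x(a))\le\eta^{-3}P^n .
\]
Replacing $a$ by $ll'a$ and using \eqref{C}, we see that
\[
\PP_{a,t}(ta\in\mathcal C,\ \bar ta\in\mathcal C)=\E_a\big(\PP_l(l^2a\in\mathcal C)\big)^2\ge\eta^2/4 .
\]
By Lemmas~\ref{nonconc} and~\ref{energy}, the other conditions fail with probability $O(\eta^3)$. So $t$ is good for $a$ with probability at least $\eta^3$. Let $\mathcal S(\bt)$ be the set of $a$ for which $t_1,\dots,t_m$ are all good. Then (1) follows from H\"older's inequality.

For (2), partition $\mathcal S(\bt)$ into cells so that, on each cell, every $\pi_M(x_j(a))$ is constant and every $g(x_j(a))$ stays in a set of diameter $1/Y$. We need at most $Y^{5n+o(1)}$ cells. Fix a cell and an element $a^*$ of it. For any $a$ in the cell,
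\[
x_j(a)=x_j(a^*)u_j\kappa_j,\qquad \kappa_j=\kappa(x_j(a^*))^{-1}\kappa(x_j(a))\in K[M],
\]
where $u_j\in G(\R)^0$ and $\dist(1,u_j)\le1/Y$.

Let $t$ be one of the $2m$ steps $t_i^{\pm1}$. Let $h_j\in\mathcal H_t$ represent the coset $\kappa_j\ba(t)K_t$ at the two primes of $t$. Modulo $K[M]$, the point $x_j(\bar ta)=x_j(a)\ba(t)$ is within $O(1/Y)$ of $x_j(a^*)h_j$. Since $\bar ta\in\mathcal C$, we get
\[
|\Psi(x_1(a^*)h_1,\dots,x_n(a^*)h_n)|\ge\eta/4 .
\]
But $\mathcal E_t(\mathbf x(a^*))\le\eta^{-3}P^n$, so there are at most $16\eta^{-5}P^n$ possibilities for $(h_1,\dots,h_n)$.

The cosets $\kappa_j\ba(l)K_l$ and $\kappa_j\ba(l)^{-1}K_l$ determine the lines spanned modulo $l$ by the second and first columns of $\kappa_j$. Hence the $2m$ tuples $(h_j)$ determine all the $\pi_{r(\bt)}(x_j(a))$. The number of values is therefore at most $Y^{5n+o(1)}(16\eta^{-5}P^n)^{2m}$, which is at most $Y^{6n}P^{2nm}$ by \eqref{sizes}.
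\end{proof}

\subsection{Three or more points}\label{three}
Let $n\ge3$ and $m=\lceil5n\Lambda^{3/2}\rceil$, so that $Y^{5n}\le P^m=Q^{o(1)}$. By Proposition~\ref{few}(1), there is a simple $\bt$ with $\PP(\mathcal S(\bt))\ge1/P$. Now combine Proposition~\ref{few}(2) with Lemma~\ref{nonconc} for $x_1,\dots,x_{n-1}$. We obtain
\[
\frac1P\le\PP(\mathcal S(\bt))\ll Y^{6n}P^{2nm}\big(Y^2P^{-4m}\big)^{n-1}\le Y^{8n}P^{-(2n-4)m}\le Y^{-2n}.
\]
This contradicts \eqref{sizes}. So \eqref{assume} is impossible for $n\ge3$.

\subsection{Two points}\label{two}
Let $x_1,x_2$ be as in Theorem~\ref{joint}. By \eqref{flip} we may assume that $y_1y_2\ge1$. We may also assume that $y_1\ge y_2$, $b_1=1$ and $b_2=b$. Increasing $R$ to $\min(y_1/y_2,q^\delta)$, if this is larger, preserves the hypotheses and strengthens the conclusion. So we may suppose that $y_1/y_2\le R^{2/\delta}$, and then
\begin{equation}\label{y2}
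y_2\ge R^{-1/\delta}.
\end{equation}
By Lemma~\ref{one} we may take $Q=R^{c_0}$. We show that \eqref{assume} is impossible for this $Q$. Below, the exponents in $Y^{O(1)}$ are absolute.

Let $C_1$ be a large absolute constant, and put
\[
m_1=\lceil C_1\Lambda^{3/2}\rceil,\qquad m_2=\lfloor\Lambda^2/20\rfloor,\qquad L=P^{m_2}=Q^{1/20+o(1)} .
\]
We consider the raised points $z_j(a)=x(b_ja,Ly_j)$. Each of them is $Q$-equidistributed, by Lemma~\ref{one}. If $d$ is the product of the numerators of $m_2$ steps, then \eqref{mult} gives
\begin{equation}\label{raise}
x_j(\bar da)=z_j(a)\,\ba(d/L)_\infty\,\ba(d)_\fin,\qquad 1\le d/L\le Y .
\end{equation}

Choose independent random tuples $\bt,\bt',\bt''$ of $m_1,m_2,m_2$ steps. Let $d'$ and $d''$ be the products of the numerators in $\bt'$ and $\bt''$, and put
\[
\mathcal S_0=d'\mathcal S(\bt,\bt')\cap d''\mathcal S(\bt,\bt'').
\]
Given $a$ and $\bt$, the two conditions defining $\mathcal S_0$ are independent and equally likely. So by Proposition~\ref{few}(1) and Cauchy--Schwarz, the average of $\PP(\mathcal S_0)$ is at least $P^{-o(1)}$. We fix tuples for which $(\bt,\bt',\bt'')$ is simple and $\PP(\mathcal S_0)\ge P^{-1/2}$. Write $r,r',r''$ for $r(\bt),r(\bt'),r(\bt'')$. Then $Y^{2C_1}\le r=Q^{o(1)}$. Put
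\[
\xi=\pi_r(z_1(a)),\quad\xi'=\pi_{r'^2}(z_1(a)),\quad\xi''=\pi_{r''^2}(z_1(a)),\quad\zeta=\pi_r(z_2(a)).
\]

\begin{lem}\label{lists}
There are a set $\mathcal S_1$ with $\PP(\mathcal S_1)\ge1/P$, and sets $\mathcal V(\xi)\subset\Pi_r$ of size at most $Y^{O(1)}r^{1/2}$, with the following property. For $a\in\mathcal S_1$, the points $z_1(a)$ and $z_2(a)$ are bounded and $\zeta\in\mathcal V(\xi)$.
\end{lem}

\begin{proof}
Let $m=m_1+m_2$. On $\mathcal S(\bt,\bt')$, the pair of patterns of $x_1,x_2$ modulo $rr'$ takes at most $Y^{12}P^{4m}$ values. So at most $Y^{-3}P^{4m}$ patterns of $x_1$ occur together with more than $Y^{15}$ patterns of $x_2$. By Lemma~\ref{nonconc}, the $a\in\mathcal S_0$ for which $x_1(\overline{d'}a)$ has such a pattern have probability $O(1/Y)$. We remove these $a$ from $\mathcal S_0$, and do the same for $\bt''$. We also remove the $a$ for which $z_1(a)$ or $z_2(a)$ is unbounded.

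Since $d'\mid r'$, we have
\[
\ba(d')^{-1}K[rr'^2]\,\ba(d')\subset K[rr'],\qquad \ba(d')K[rr']\,\ba(d')^{-1}\subset K[r].
\]
For the remaining $a$, each of the following therefore determines the next up to $Y^{O(1)}$ possibilities:
\[
(\xi,\xi'),\qquad \pi_{rr'}(x_1(\overline{d'}a)),\qquad \pi_{rr'}(x_2(\overline{d'}a)),\qquad\zeta .
\]
The first and third implications come from \eqref{raise} and Lemma~\ref{transfer}, and the second from the removal just made. The same is true with $\bt''$. Hence there are sets $\mathcal U'(\xi,\xi')$ and $\mathcal U''(\xi,\xi'')$, of size $Y^{O(1)}$, such that
\[
\zeta\in\mathcal U'(\xi,\xi')\cap\mathcal U''(\xi,\xi'').
\]

Let $\mathcal V(\xi)$ consist of the elements that lie in $\mathcal U'(\xi,\xi')$ for a proportion at least $r^{-1/2}$ of all $\xi'\in\Pi_{r'^2}$. Then $|\mathcal V(\xi)|\le Y^{O(1)}r^{1/2}$. For fixed $\xi$ and $\xi''$, the proportion of $\xi'$ for which $\mathcal U'(\xi,\xi')$ meets $\mathcal U''(\xi,\xi'')\setminus\mathcal V(\xi)$ is at most $Y^{O(1)}r^{-1/2}$. Since $|\Pi_{rr'^2r''^2}|\le Q^{4/5+o(1)}$, Lemma~\ref{nonconc} applies to $(\xi,\xi',\xi'')$. It shows that the remaining $a$ with $\zeta\notin\mathcal V(\xi)$ have probability at most $Y^{O(1)}r^{-1/2}$. This is at most $1/Y$ if $C_1$ is large, and removing these $a$ gives $\mathcal S_1$.
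\end{proof}

We now apply Lemma~\ref{poisson} to $\mathcal S_1$, with $y=Ly_1$ and $y'=Ly_2$. Its numerical hypotheses hold with $A=21/(c_0\delta)$, by \eqref{sizes}, \eqref{y2} and the bound $L^2\le R\le q^\delta$.

For $a\in\mathcal S_1$, there is $\gamma\in\mathrm{GL}_2(\Z)$ such that the matrix $B_a=\gamma g_{ab}$ satisfies $g(z_2(a))=B_a\ba(y')$ and $\kappa(z_2(a))=B_a$. Let $(u_a,v_a)$ be its first row. Then $v_a\equiv abu_a \bmod q$. Moreover $|u_a|\le U$ and $|v_a|\le V$, because $z_2(a)$ is bounded.

Let $a$ run through the elements of $\mathcal S_1$ in a progression $\{a_0+rj:1\le j\le J\}$. By \eqref{add}, any two of the points $z_1(a)$ differ by an element of $K[r]$ and a real matrix of norm $1$. So by Lemma~\ref{transfer}, $\xi$ takes $Y^{O(1)}$ values, and by Lemma~\ref{lists}, $\zeta$ takes at most $Y^{O(1)}r^{1/2}$ values. Now $\zeta$ determines $B_a$ modulo $r$ up to a diagonal factor on the right. Since $\det B_a=\pm q$, this leaves at most $2r$ possibilities. Thus we may take $D=Y^{O(1)}r^{3/2}$, and Lemma~\ref{poisson} gives
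\[
\frac{\varphi(q)}{qP}\le\frac{|\mathcal S_1|}q\ll Y^{O(1)}r^{-1/2}\le Y^{O(1)-C_1}.
\]
For large $C_1$ this contradicts \eqref{sizes}.

\begin{proof}[Proof of Theorem~\ref{joint}]
Put $Q_1=R^{c_0}$ and $Q_n=Q_{n-1}^{1/(2\Lambda^5)}$. By induction, any $n$ points satisfying the hypotheses are $Q_n$-equidistributed. This is Lemma~\ref{one} for $n=1$, Section~\ref{two} for $n=2$, and Section~\ref{three} for $n\ge3$. Finally, $Q_n\ge R^{1/\Lambda^{5n}}\ge\exp((\log q)^{\delta/2})$ for large $q$.
\end{proof}

\section{Proof of Theorem~\ref{MAIN}}\label{PfMAIN}

We first prove Theorem~\ref{indep}. We may assume that $\epsilon\le1/10$. Fix $0<\delta\le\epsilon/4$, and let $T$, $S$ and $S_\delta$ be as in Lemma~\ref{ends}.

\begin{lem}\label{cumulants}
Let $\mathcal K_n$ be the $n$-th cumulant of $S_\delta$. Then
\[
\mathcal K_1=o(1),\qquad \mathcal K_2=(C_fT+O(1))\sum_ic_i^2,\qquad \mathcal K_n=o\big((kT)^{n/2}\big)\quad(n\ge3).
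\]
\end{lem}

\begin{proof}
For $\alpha=(i,s)\in\{1,\dots,k\}\times[-T,T]$, put $\omega_\alpha(a)=\omega(x(b_ia,e^s))$. Define the distance between $(i,s)$ and $(i',s')$ to be $|s-s'|$ if $i=i'$, and $\infty$ otherwise. By multilinearity, $\mathcal K_n$ is the integral over $\alpha_1,\dots,\alpha_n$ of the joint cumulant of $\omega_{\alpha_1},\dots,\omega_{\alpha_n}$, weighted by $c_{i_1}\cdots c_{i_n}$. Put
\[
D_0=(\log q)^{\epsilon/2}\log2k,\qquad D_\nu=D_0(\log q)^{-\nu\epsilon/(4n^2)}\quad(0\le\nu\le n^2).
\]
The hypothesis on heights gives $\log 2k\le(\log q)^{1-\epsilon}$. Hence
\[
(\log q)^{\epsilon/4}\log2k\le D_\nu\le(\log q)^{1-\epsilon/2}.
\]

Suppose that two of the $\alpha_j$ are at distance greater than $D_0$. There are fewer than $n^2$ mutual distances, so for some $\nu<n^2$ none of them lies in $(D_{\nu+1},D_\nu]$. Being within distance $D_{\nu+1}$ is then an equivalence relation on the $\alpha_j$, with at least two classes. Choose a representative of each class. The corresponding points are $e^{D_\nu}$-separated. A product of variables $\omega_{\alpha_j}$ from one class is, up to a constant factor, a test function of complexity $O(e^{D_{\nu+1}})$ evaluated at the representative.

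Apply Theorem~\ref{joint} with $R=e^{D_\nu}$. It shows that every joint moment of the $\omega_{\alpha_j}$ factors over the classes, with an error
\[
\ll\exp\big(-D_\nu/(\log\log q)^{5n}\big)=o\big((kT)^{-n}\big).
\]
A joint cumulant is a polynomial in the joint moments, and it vanishes when these factor exactly. So such tuples contribute $o(1)$ to $\mathcal K_n$.

The remaining tuples have total measure $O(kTD_0^{n-1})$, and $D_0\ll(kT)^{1/10}$. This proves the claim for $n\ge3$. For $n=1,2$ we apply Lemma~\ref{one}, noting that $k$ and $e^{D_0}$ are $q^{o(1)}$. It gives $\E\,\omega_\alpha\ll q^{-c_0}$. It also shows that, for $|s|\le D_0$, the covariance of $\omega_{(i,s')}$ and $\omega_{(i,s'+s)}$ equals \eqref{rho} up to $O(q^{-c_0})$. The integral of \eqref{rho} over $\R$ is $C_f/2$, and the formula for $\mathcal K_2$ follows.
\end{proof}

Put $\sigma^2=C_f\log q\sum_ic_i^2$, so that $\sigma^2\asymp_{f,\epsilon}kT$. By Lemma~\ref{cumulants}, the moments of $S_\delta/\sigma$ converge to those of the normal law of mean $0$ and variance $1-\delta$. So $S_\delta/\sigma$ converges to this law. By Lemma~\ref{ends},
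\[
\limsup_{q\to\infty}\ \E\,|S/\sigma-S_\delta/\sigma|^2\ll_{f,\epsilon}\delta .
\]
Letting $\delta\to0$ proves Theorem~\ref{indep}. Theorem~\ref{MAIN} is the case in which all $c_i=1$ and the $b_i$ represent $H/\{\pm1\}$. \qed

\begin{proof}[Proof of Corollary~\ref{primes}]
Let $q$ be prime and $h\in H\setminus\{\pm1\}$. Choose $u,v$ with $v\equiv hu \bmod q$ and $|uv|=\hgt(h)<q$. Then $|u|\ne|v|$, and $q$ divides the non-zero integer $u^{2k}-v^{2k}$. In particular $\hgt(h)\ge q^{1/(2k)}$.

In case (1) we have $2k\le(\log q)^{1-\epsilon}$, so \eqref{hyp} holds with $\epsilon/2$ for large $q$. In case (2) we have $2k\le\exp((\log q)^{1-\epsilon})$. If \eqref{hyp} fails with $\epsilon/2$ for some such field with $q\le x$, then $k$, $|u|$ and $|v|$ are at most $\exp((\log x)^{1-\epsilon/2})$. There are $x^{o(1)}$ such triples, and each integer $u^{2k}-v^{2k}$ has $x^{o(1)}$ prime factors. For all other primes Theorem~\ref{MAIN} applies.
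\end{proof}

{\footnotesize
\begin{thebibliography}{99}

\bibitem{As} E.~Assing, \emph{Unipotent mixing for general moduli}, arXiv:2411.04518.

\bibitem{BG} M.~Bj\"orklund and A.~Gorodnik, \emph{Central limit theorems for group actions which are exponentially mixing of all orders}, J. Anal. Math. 141 (2020).

\bibitem{BBR} V.~Blomer, F.~Brumley and M.~Radziwi\l\l, \emph{Joint Linnik problems}, arXiv:2603.05609.

\bibitem{BBMM} V.~Blomer, A.~Burungale, Ph.~Michel and J.-H.~Min, \emph{Generation of Hecke fields by squares of cyclotomic twists of modular $L$-values}, arXiv:2503.15040.

\bibitem{BFKMMS} V.~Blomer, \'E.~Fouvry, E.~Kowalski, Ph.~Michel, D.~Mili\'cevi\'c and W.~Sawin, \emph{The second moment theory of families of $L$-functions: the case of twisted Hecke $L$-functions}, Mem. Amer. Math. Soc. 282 (2023).

\bibitem{BM} V.~Blomer and Ph.~Michel, \emph{The unipotent mixing conjecture}, J. Anal. Math. 151 (2023), 25--57.

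\bibitem{DHKL} N.~Diamantis, J.~Hoffstein, E.~M.~K{\i}ral and M.~Lee, \emph{Additive twists and a conjecture by Mazur, Rubin and Stein}, J. Number Theory 209 (2020).

\bibitem{EL} M.~Einsiedler and E.~Lindenstrauss, \emph{Joinings of higher rank torus actions on homogeneous spaces}, Publ. Math. IH\'ES 129 (2019), 83--127.

\bibitem{GZ} H.~Geng and S.~Zhai, \emph{On Greenberg's conjecture for elliptic curves}, arXiv:2612.29268.

\bibitem{KS} H.~Kim and P.~Sarnak, \emph{Refined estimates towards the Ramanujan and Selberg conjectures}, Appendix 2 to H.~Kim, J. Amer. Math. Soc. 16 (2003), 139--183.

\bibitem{KL} T.~Kim and J.~Lee, \emph{Fixed denominator central limit theorems}, arXiv:2612.32020.

\bibitem{MR} B.~Mazur and K.~Rubin, \emph{Arithmetic conjectures suggested by the statistical behavior of modular symbols}, arXiv:1910.12798.

\bibitem{PR} Y.~Petridis and M.~Risager, \emph{Arithmetic statistics of modular symbols}, Invent. Math. 212 (2018), 997--1053.

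\bibitem{Ta} T.~Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi 4 (2016), e8.

\bibitem{Ve} A.~Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. 172 (2010), 989--1094.

\end{thebibliography}
}

\end{document}
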